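\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Simply connected isospectral manifolds]
{Simply connected isospectral manifolds of different homotopy type in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension from seven on we construct two simply connected closed Riemannian manifolds which have the same Laplace spectrum and are not homotopy equivalent. The examples come from factorizations of heat traces. One of these shows that $SU(3)$, with a left-invariant metric, is isospectral to $S^2\times S^3\times S^3$.
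\end{abstract}

\maketitle

\section*{Introduction}

The question considered here is whether the spectrum of the Laplacian on functions determines the topology of a simply connected closed Riemannian manifold. When a fundamental group is allowed, the answer has long been known to be negative, even in small dimensions \cite{I,V}. Those examples, like the ones given by Sunada's theorem \cite{Sun}, are quotients of a single manifold by two discrete groups, and they say nothing about the simply connected case.

Simply connected isospectral manifolds have come from two sources. The first is the method of torus actions \cite{G1,G2,Sc1,Sc2}. It works in low dimensions, for instance on $S^5$, but its simply connected examples are different metrics on one manifold.

The second is Sutton's extension of Sunada's theorem to connected groups \cite{Sut}, which requires two subgroups with the same dimension data in the sense of \cite{LP}. An, Yu and Yu \cite{AYY} found such a pair, namely $U(2m+1)$ and $SO(2m+2)\times Sp(m)$ inside $SU(4m+2)$. In this way they obtained the first simply connected isospectral manifolds which are not homeomorphic. Their smallest example has dimension $26$. As far as we know, the question has remained open in all smaller dimensions from four on. (In dimensions two and three there are only spheres.)

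We answer it in the negative in every dimension $n\ge7$. Our manifolds are not even homotopy equivalent. Dimensions $4$, $5$ and $6$ are not settled here.

The underlying observation is that the heat trace of a manifold can be a product although the manifold is not. Sometimes both factors are heat traces, and this gives an isospectral pair at once. In other cases one factor is not a heat trace, but it is shared by two manifolds and can be moved from one to the other.

Sections 1 and 2 treat a factorization of the second kind, for a particular Berger metric on $S^3$. Since it respects a circle action, it passes to fibre bundles. In Section 3 it yields the pair of dimension seven, and also $2^k$ isospectral manifolds of dimension $9k$, all simply connected and of different homotopy types.

Sections 4 and 5 treat a factorization of the first kind. We show that the complex Stiefel manifold $U(2m+1)/U(2l+1)$ is isospectral to the product of a real and a quaternionic Stiefel manifold. The same proof shows that the two groups of \cite{AYY} are themselves isospectral. Section 6 contains the topological consequences, including a homogeneous pair of dimension eight and the theorem for all $n\ge7$.

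Several ingredients are classical. Comparing spectra one weight at a time is the principle of the torus method, and Proposition 1.1 is a case of the theory in \cite{BB}. The spectrum of Berger spheres is in \cite{T}. The heat trace of a classical group appears as a Hankel determinant in two-dimensional Yang--Mills theory \cite{GM,FMS}. The splitting of a determinant into an even and an odd part is familiar from random matrix theory \cite{F,R}, and an identity of this type underlies \cite{AYY}. We include proofs of what we use, apart from standard facts of representation theory and topology.

\section*{Table of contents}

\begin{enumerate}
\item[1.] Heat traces and circle actions
\item[2.] The sphere $\Sigma$
\item[3.] The examples of dimension seven
\item[4.] Determinants attached to the classical groups
\item[5.] The splitting of complex Stiefel manifolds
\item[6.] Some applications
\end{enumerate}

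\section{Heat traces and circle actions}

All manifolds are closed and connected. The \emph{heat trace} of a Riemannian manifold $M$ is
\[
Z_M(t)=\sum e^{-t\lambda}\qquad(t>0),
\]
where $\lambda$ runs over the eigenvalues of the Laplacian on functions, with multiplicity. Two manifolds are isospectral exactly when their heat traces agree. For Riemannian products, $Z_{M\times N}=Z_MZ_N$.

Let the circle $\T=\{z\in\C:|z|=1\}$ act isometrically on a manifold $F$. A function $\varphi$ on $F$ has \emph{weight} $j\in\Z$ if $\varphi(zy)=z^j\varphi(y)$. The Laplacian preserves the functions of weight $j$, and we write $Z_{F,j}$ for the heat trace on this subspace. Thus $Z_F=\sum_jZ_{F,j}$.

Let $P$ be a principal $\T$-bundle, with a connection, over a Riemannian manifold $B$. We denote by $P[F]$ the associated bundle with fibre $F$, that is, $P\times F$ modulo $(pz,y)\sim(p,zy)$. It has a unique metric such that
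\begin{enumerate}
\item[(i)] each fibre carries the metric of $F$;
\item[(ii)] the horizontal spaces of the connection are orthogonal to the fibres and project isometrically to $B$.
\end{enumerate}
The functions $u$ on $P$ with $u(pz)=z^ju(p)$ are the sections of a Hermitian line bundle over $B$, with a connection $\nabla$. We write $Y_{P,j}$ for the heat trace of $\nabla^*\nabla$ on this line bundle. It does not involve $F$.

\begin{proposition}
$Z_{P[F]}=\sum_{j\in\Z}Y_{P,j}\,Z_{F,j}$.
\end{proposition}

\begin{proof}
Choose a local section of $P$ over $U\subset B$. Let $\alpha$ be the corresponding real connection form, and let $\xi$ be the vector field generating the action on $F$. On $U\times F$ the horizontal lift of $X$ is $X-\alpha(X)\xi$. So the Riemannian measure is the product measure, and
\begin{equation}
|df|^2=|d_Bf-(\xi f)\alpha|^2+|d_Ff|^2 .
\end{equation}

Take an orthonormal basis of $L^2(F)$ consisting of eigenfunctions $\varphi$, each having a weight. If $\varphi$ has weight $j$ and eigenvalue $\mu$, let $E_\varphi$ be the space of functions $u(p)\varphi(y)$ with $u(pz)=z^ju(p)$. These are well defined on $P[F]$, and $L^2(P[F])$ is the orthogonal sum of the $E_\varphi$.

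Since $\xi\varphi=ij\varphi$, (1.1) shows that the $E_\varphi$ are also orthogonal for the Dirichlet form, and that on $E_\varphi$ this form is
\[
\int_B\big(|du-iju\alpha|^2+\mu|u|^2\big)=\int_B\big(|\nabla u|^2+\mu|u|^2\big).
\]
Hence $E_\varphi$ contributes $e^{-t\mu}Y_{P,j}(t)$. Summing over $\varphi$ gives the statement.
\end{proof}

\section{The sphere $\Sigma$}

Let $\Sigma$ be the unit sphere of $\C^2$ with the following metric. On the tangent line to the Hopf fibre it is the round metric. On the orthogonal plane it is twice the round metric, and the line and the plane remain orthogonal. The circle acts isometrically on $\Sigma$ by
\[
z\cdot(\zeta_1,\zeta_2)=(z\zeta_1,\zeta_2).
\]
Note that this is not the Hopf action.

By $S^2$ we mean the round unit sphere in $\C\oplus\R$, on which $\T$ acts by rotating the first coordinate. We set
\[
\psi(t)=\sum_{q=0}^\infty e^{-tq(q+1)} .
\]

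\begin{proposition}
For every $j\in\Z$ we have $Z_{\Sigma,j}=\psi\,Z_{S^2,j}$. In particular $Z_\Sigma=\psi\,Z_{S^2}$.
\end{proposition}

\begin{proof}
$L^2(\Sigma)$ is the orthogonal sum of the spaces $\mathcal H^{p,q}$, $p,q\ge0$, of harmonic polynomials of degree $p$ in $\zeta$ and degree $q$ in $\bar\zeta$. On $\mathcal H^{p,q}$ the round Laplacian equals $(p+q)(p+q+2)$. Its part along the Hopf fibres equals $(p-q)^2$, so the remaining part equals $4pq+2p+2q$. The change of metric halves the latter. Therefore the Laplacian of $\Sigma$ acts on $\mathcal H^{p,q}$ as
\[
(p-q)^2+2pq+p+q=p(p+1)+q(q+1).
\]

The monomials of bidegree $(p,q)$ have the weights $a-b$, with $0\le a\le p$ and $0\le b\le q$. Removing the weights of bidegree $(p-1,q-1)$ leaves the pairs with $a=p$ or $b=q$. So $\mathcal H^{p,q}$ contains each weight $j$ with $-q\le j\le p$ exactly once, and no other.

For $j\ge0$ the condition on $(p,q)$ is $p\ge j$, with $q$ free. For $j<0$ it is $q\ge|j|$, with $p$ free. In both cases
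\[
Z_{\Sigma,j}(t)=\psi(t)\sum_{p\ge|j|}e^{-tp(p+1)} .
\]
The last sum is $Z_{S^2,j}(t)$, because the spherical harmonics of degree $p$ on $S^2$ have eigenvalue $p(p+1)$ and contain each of the weights $-p,\dots,p$ once.
\end{proof}

\begin{theorem}
For any principal $\T$-bundle $P$ with connection over a Riemannian manifold $B$, the manifolds
\[
P[\Sigma]\times S^2\qquad\text{and}\qquad P[S^2]\times\Sigma
\]
are isospectral.
\end{theorem}

\begin{proof}
By Propositions 1.1 and 2.1, $Z_{P[\Sigma]}=\psi\,Z_{P[S^2]}$. Hence both heat traces are equal to $\psi\,Z_{P[S^2]}\,Z_{S^2}$.
\end{proof}

\section{The examples of dimension seven}

Let $L$ be the complex line bundle associated with $P$, and let $e$ be its Euler class. Then $P[\Sigma]$ and $P[S^2]$ are the unit sphere bundles of $L\oplus\C$ and $L\oplus\R$. Both are simply connected if $B$ is. We take cohomology with coefficients in a field $\F$, and we do not distinguish a class on $B$ from its pull-back.

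\begin{lemma}
\begin{enumerate}
\item[(i)] The map $H^*(B)\to H^*(P[\Sigma])$ is injective, and it is bijective in degree two.
\item[(ii)] $H^*(P[S^2])$ is a free $H^*(B)$-module with basis $1,y$, where $y$ has degree two and $y^2=ey$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $P[\Sigma]$ has a section, given by the trivial summand $\C$. This proves injectivity, and the rest of (i) follows from the Gysin sequence.

The bundle $P[S^2]$ has a section $\iota$ with normal bundle $L$, given by a pole of $S^2$. Let $y=\iota_*1$ be the class defined by the Thom class of this section. It restricts to a generator on each fibre, so $1,y$ is a basis by the Leray--Hirsch theorem. Finally, $y^2=\iota_*\iota^*y=\iota_*e=ey$.
\end{proof}

\begin{theorem}
Let $P$ be the Hopf bundle over the two-sphere, with any connection and any metric on the base. Then
\[
M_1=P[\Sigma]\times S^2,\qquad M_2=P[S^2]\times\Sigma
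\]
are simply connected isospectral manifolds of dimension seven. They are not homotopy equivalent.
\end{theorem}

\begin{proof}
Only the last assertion remains to be proved. Take $\F=\Z/2$, so that $e$ generates the second cohomology of the base.

By Lemma 3.1(i), $H^2(M_1)$ is spanned by $e$ and by the generator $b$ coming from the factor $S^2$. We have $e^2=b^2=0$, and squaring is additive modulo two. So every element of $H^2(M_1)$ has square zero. On the other hand, $y^2=ey\ne0$ in $H^4(M_2)$, by Lemma 3.1(ii).
\end{proof}

Over the base $\C P^2$ the cohomology retains more information about $e$, and this leads to large isospectral families.

\begin{theorem}
For every $k\ge1$ there are $2^k$ simply connected isospectral manifolds of dimension $9k$, no two of which are homotopy equivalent.
\end{theorem}

\begin{proof}
Let $x$ generate $H^2(\C P^2;\Z)$. For an odd prime $p$, let $P_p$ be the bundle with $e=px$, with some connection. By Theorem 2.2, the nine-dimensional manifolds
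\[
X_p=P_p[\Sigma]\times S^2,\qquad X'_p=P_p[S^2]\times\Sigma
\]
are isospectral. Fix a set $\Pi$ of $k$ odd primes. The manifolds
\[
N_I=\prod_{p\in I}X'_p\times\prod_{p\in\Pi\setminus I}X_p\qquad(I\subset\Pi)
\]
are then simply connected and isospectral. We show that the cohomology rings of $N_I$ determine $I$.

For $\F$ of characteristic different from two, let $\nu_\F(N)$ be the number of lines in $H^2(N;\F)$ whose elements have square zero. In a product of simply connected spaces, a class of degree two is a sum $\sum v_i$ of classes from the factors. Its square has the K\"unneth components $v_i^2$ and $2v_i\otimes v_j$. It vanishes only if at most one $v_i$ is non-zero. So $\nu_\F$ is additive on our products.

By Lemma 3.1, on $X_p$ and $X'_p$ respectively,
\[
(\alpha x+\beta b)^2=\alpha^2x^2+2\alpha\beta\,xb,\qquad
(\alpha x+\beta y)^2=\alpha^2x^2+(2\alpha\beta+p\beta^2)\,xy ,
\]
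and in each formula the two classes on the right are independent. Hence $\nu_\F(X_p)=1$ for every such $\F$. Also, $\nu_\F(X'_p)$ is $1$ if $\F$ has characteristic $p$, and $0$ otherwise. It follows that, for $p\in\Pi$, the difference $\nu_{\Z/p}(N_I)-\nu_\Q(N_I)$ is $1$ if $p\in I$ and $0$ if $p\notin I$.
\end{proof}

\section{Determinants attached to the classical groups}

We now turn to homogeneous examples. This section and the next are independent of Sections 1--3.

Let $G$ be a compact connected Lie group with a bi-invariant metric. For a closed subgroup $H$, we give $G/H$ the metric for which $G\to G/H$ is a Riemannian submersion. Let $\chi_\lambda$ be the irreducible character with highest weight $\lambda$, let $\rho$ be half the sum of the positive roots, and set
\[
h_t=\sum_\lambda\chi_\lambda(1)\,\chi_\lambda\,e^{-t(|\lambda+\rho|^2-|\rho|^2)} .
\]
The Laplacian of $G/H$ is induced by the Casimir operator. So the Peter--Weyl theorem gives
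\begin{equation}
Z_{G/H}(t)=\int_Hh_t ,
\end{equation}
where Haar measures are always normalized to have mass one.

We use the inner product $-\tr XY$ on $\mathfrak u(N)$. On $\mathfrak{so}(N)$, and on $\mathfrak{sp}(m)\subset\mathfrak u(2m)$, we use $-\frac12\tr XY$. With these choices the usual angular coordinates on the maximal tori are orthonormal.

Let $R=\R[z,z^{-1}]$, with the inner product $\langle\ ,\ \rangle$ for which the powers $z^a$ are orthonormal. Let $R^+$ and $R^-$ be the subspaces of elements which are even and odd under $z\mapsto z^{-1}$. Setting
\[
w=z+z^{-1}-2,\qquad s=z-z^{-1},
\]
we have $R^+=\R[w]$ and $R^-=s\,\R[w]$. We shall handle three cases at the same time. Each consists of a space $\cR$, an orthonormal basis $\{e_a\}$ of $\cR$, and a sequence of groups $G_m$, $m\ge0$:
\[
\begin{array}{llll}
\text{(U)}&\cR=R,&e_a=z^a\quad(a\in\Z),&G_m=U(2m+1);\\[2pt]
\text{(O)}&\cR=R^+,&e_0=1,\ \ e_a=(z^a+z^{-a})/\sqrt2\quad(a\ge1),&G_m=SO(2m+2);\\[2pt]
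\text{(S)}&\cR=R^-,&e_a=(z^a-z^{-a})/\sqrt2\quad(a\ge1),&G_m=Sp(m).
\end{array}
\]

Let $A_m$ be the set of indices with $|a|\le m$, and let $\cR_m$ be the span of the corresponding $e_a$. We list these as $p_1,\dots,p_r$, in decreasing order of the index. In each case $r$ is the rank of $G_m$, and the elements of $A_m$ are the coordinates of $\rho$. For $f_1,\dots,f_r\in\cR$ we define, on the maximal torus of $G_m$,
\[
[f_1,\dots,f_r](z_1,\dots,z_r)=\frac{\det\big(f_i(z_j)\big)}{\det\big(p_i(z_j)\big)} .
\]
Empty determinants are equal to $1$. If $A$ is a set of $r$ indices, $[e_A]$ denotes the bracket of the $e_a$, $a\in A$, in decreasing order. We write $\|A\|^2=\sum_{a\in A}a^2$.

\begin{lemma}
Every bracket extends to a class function on $G_m$. Moreover,
\begin{equation}
h_t=\sum_A[e_A](1)\,[e_A]\,e^{-t(\|A\|^2-\|A_m\|^2)} ,
\end{equation}
\begin{equation}
\int_{G_m}[f_1,\dots,f_r]=\det\big(\langle f_i,p_j\rangle\big).
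\end{equation}
\end{lemma}

\begin{proof}
We use Weyl's character formula in its determinantal form \cite[\S24.2]{FH}. In cases (U) and (S) the vectors $\lambda+\rho$ are the decreasing sequences of $r$ indices. The character corresponding to the set $A$ is $[e_A]$.

In case (O), $\lambda+\rho$ is a sequence of integers $a_1>\dots>a_m>|a_{m+1}|$, and
\[
\chi_\lambda=\frac{\det(z_j^{a_i}+z_j^{-a_i})+\det(z_j^{a_i}-z_j^{-a_i})}
{\det(z_j^{m+1-i}+z_j^{-(m+1-i)})} .
\]
Let $A=\{a_1,\dots,a_m,|a_{m+1}|\}$. If $a_{m+1}=0$, this formula reads $\chi_\lambda=[e_A]$. Otherwise two characters $\chi_\pm$ belong to $A$, according to the sign of $a_{m+1}$. They have the same degree, and $\chi_++\chi_-=\sqrt2\,[e_A]$. Hence
\[
\chi_+(1)\chi_++\chi_-(1)\chi_-=[e_A](1)\,[e_A].
\]
This proves (4.2), and the first assertion follows by multilinearity.

Both sides of (4.3) are multilinear and alternating. On the sequence $e_A$ both are equal to $1$ if $A=A_m$ and to $0$ otherwise, since non-trivial irreducible characters have integral zero.
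\end{proof}

We need the analogue of (4.3) for integrals over a subgroup $H$ of $G_m$. Here $H$ is either the trivial group or $G_l$, $0\le l<m$, embedded as a diagonal block. Let $R_l^\perp$ be the span of the $z^a$ with $|a|>l$, and set
\begin{equation}
K_1=w^{m+1}R^+\oplus w^mR^-,\qquad K_{G_l}=w^{m-l}R_l^\perp .
\end{equation}
The subscript $1$ stands for the trivial group. In each of the three cases we put $\cK_H=K_H\cap\cR$. (In case (S) the group $G_0$ is trivial, and the two definitions agree.)

\begin{proposition}
We have $\cR=\cR_m\oplus\cK_H$. If $\pi_H$ is the projection of $\cR$ onto $\cR_m$ along $\cK_H$, then
\begin{equation}
\int_H[f_1,\dots,f_r]=\det\big(\langle\pi_Hf_i,p_j\rangle\big).
\end{equation}
\end{proposition}

\begin{proof}
The space $R^+_m$ has the basis $w^j$, $0\le j\le m$, and $R^-_m$ has the basis $sw^j$, $0\le j<m$. This gives the direct sum for trivial $H$. For $H=G_l$, put $k=m-l$ and
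\[
N=\cR\cap\operatorname{span}\{w^j,\ sw^j:0\le j<k\}.
\]
Then
\begin{equation}
\cR=w^k\cR\oplus N,\qquad \cR_m=w^k\cR_l\oplus N .
\end{equation}
Since $\cR=\cR_l\oplus(\cR\cap R_l^\perp)$, the direct sum follows again.

Both sides of (4.5) are multilinear and alternating, and both equal $1$ on $p_1,\dots,p_r$. It is therefore enough to show that the left-hand side vanishes when $f_1\in\cK_H$.

Let $r'$ be the rank of $H$ and $d=r-r'$. The maximal torus of $H$ consists of the points $(z_1,\dots,z_{r'},1,\dots,1)$. For $f\in\cR$ define $J_\nu f$ as follows: in case (U) it is the coefficient of $(z-1)^\nu$ in the Taylor expansion of $f$; in case (O) it is the coefficient of $w^\nu$ in $f$; in case (S) it is the coefficient of $w^\nu$ in $f/s$. Consider the row vector
\[
v(f)=\big(f(z_1),\dots,f(z_{r'}),\,J_0f,\dots,J_{d-1}f\big).
\]
Take divided differences of the last $d$ columns in the two determinants defining the bracket, after dividing these columns by $s(z_j)$ in case (S). Letting the last $d$ variables tend to $1$, we obtain
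\begin{equation}
[f_1,\dots,f_r](z_1,\dots,z_{r'},1,\dots,1)=\frac{\det\big(v(f_i)\big)}{\det\big(v(p_i)\big)}
\end{equation}
wherever the denominator is not zero.

Suppose that $H$ is trivial, so that $d=r$. The common kernel of $J_0,\dots,J_{r-1}$ is $\cK_1$. This is clear in cases (O) and (S). In case (U), $K_1$ is contained in $(z-1)^{2m+1}R$, and both have codimension $2m+1$. So the denominator in (4.7) is not zero, and the numerator vanishes if $f_1\in\cK_1$.

Suppose now that $H=G_l$. Then $d=2k$ in case (U) and $d=k$ in the other two. The common kernel of $J_0,\dots,J_{d-1}$ is $w^k\cR$. Fix a basis $n_1,\dots,n_d$ of $N$. By (4.6), $c=\det(J_{\nu-1}n_i)$ is not zero. For $g_1,\dots,g_{r'}\in\cR$, the matrix whose rows are $v(w^kg_1),\dots,v(w^kg_{r'}),v(n_1),\dots,v(n_d)$ is block triangular. Its determinant is
\[
c\,\det\big(g_i(z_j)\big)\prod_{j=1}^{r'}w(z_j)^k .
\]
By (4.6), the denominator in (4.7) is a non-zero multiple of this expression, with the $g_i$ equal to the standard basis of $\cR_l$. Consequently
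\begin{equation}
[w^kg_1,\dots,w^kg_{r'},n_1,\dots,n_d]\big|_H=c'\,[g_1,\dots,g_{r'}]_H ,
\end{equation}
where $c'$ is a constant and the bracket on the right is that of $H$.

Let $f_1=w^kg_1$, with $g_1$ orthogonal to $\cR_l$. By multilinearity we may assume that each of the other $f_i$ is either in $w^k\cR$ or one of the $n_j$, no $n_j$ being repeated. If some $n_j$ is missing, the last $d$ columns in the numerator of (4.7) are dependent, and the bracket vanishes on $H$. If all of them occur, (4.8) applies. The integral over $H$ then vanishes by (4.3), used for the group $H$, because $g_1$ is orthogonal to $\cR_l$.
\end{proof}

\section{The splitting of complex Stiefel manifolds}

We keep the notation of Section 4. For $n\ge m$, let $\Theta_n(t)$ be the $r\times r$ matrix with entries
\begin{equation}
\Theta_n(t)_{ij}=\sum_{|a|\le n}e^{-ta^2}\,\langle\pi_1e_a,p_i\rangle\,\langle\pi_He_a,p_j\rangle .
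\end{equation}

\begin{lemma}
In each of the three cases,
\[
Z_{G_m/H}(t)=e^{t\|A_m\|^2}\lim_{n\to\infty}\det\Theta_n(t).
\]
\end{lemma}

\begin{proof}
Insert (4.2) in (4.1). Apply Proposition 4.2 to the integral of $[e_A]$ over $H$, and also, with the trivial subgroup, to $[e_A](1)$. The term corresponding to $A$ becomes
\[
e^{t\|A_m\|^2}\det\big(\langle\pi_1e_a,p_i\rangle\big)_{a\in A,\,i}\,
\det\big(\langle\pi_He_a,p_j\rangle\big)_{a\in A,\,j}\,\prod_{a\in A}e^{-ta^2}.
\]
By the Cauchy--Binet formula, the sum of these terms over the sets $A\subset A_n$ is $e^{t\|A_m\|^2}\det\Theta_n(t)$. These partial sums converge to the heat trace.
\end{proof}

\begin{theorem}
Let $m\ge1$, and let the groups carry the metrics fixed in Section 4.
\begin{enumerate}
\item[(i)] For $0\le l<m$, the manifolds
\[
\frac{U(2m+1)}{U(2l+1)}\qquad\text{and}\qquad
\frac{SO(2m+2)}{SO(2l+2)}\times\frac{Sp(m)}{Sp(l)}
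\]
are isospectral.
\item[(ii)] The groups $U(2m+1)$ and $SO(2m+2)\times Sp(m)$ are isospectral.
\end{enumerate}
\end{theorem}

\begin{proof}
In all three cases we take $H=G_l$ for (i), and $H$ trivial for (ii). Superscripts indicate the case.

Consider case (U). The determinant of $\Theta^{\rm U}_n$ does not change if $p_1,\dots,p_r$ is replaced by another orthonormal basis of $R_m$. The sum (5.1) does not change if, for $a\ge1$, the pair $z^a,z^{-a}$ is replaced by another orthonormal basis of the plane that it spans. In both places we may therefore use the union of the bases of cases (O) and (S).

The spaces (4.4) are stable under $z\mapsto z^{-1}$, so each is the sum of its intersections with $R^+$ and $R^-$. The same holds for $R_m$. It follows that the projections $\pi_1$ and $\pi_H$ of case (U) preserve $R^+$ and $R^-$. Their restrictions to these subspaces are the projections of cases (O) and (S).

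As $R^+$ and $R^-$ are orthogonal, the matrix in the new bases is block diagonal, with blocks $\Theta_n^{\rm O}$ and $\Theta_n^{\rm S}$. Hence
\[
\det\Theta_n^{\rm U}=\det\Theta_n^{\rm O}\,\det\Theta_n^{\rm S}.
\]
Also,
\[
\|A_m^{\rm U}\|^2=2\sum_{a=1}^ma^2=\|A_m^{\rm O}\|^2+\|A_m^{\rm S}\|^2 .
\]
By Lemma 5.1, the heat trace in case (U) is the product of the other two.
\end{proof}

\section{Some applications}

We begin with the smallest case of Theorem 5.2(i).

\begin{corollary}
The group $SU(3)$, with the left-invariant metric given on $\mathfrak{su}(3)$ by
\[
|X|^2=-\tr X^2-|X_{11}|^2 ,
\]
is isospectral to $S^2\times S^3\times S^3$ with a homogeneous metric. These manifolds are simply connected, and their second Betti numbers are $0$ and $1$.
\end{corollary}

\begin{proof}
Take $m=1$ and $l=0$, with $U(1)=\{\diag(z,1,1)\}$. The group $SU(3)$ acts simply transitively and isometrically on $U(3)/U(1)$. The length of $X\in\mathfrak{su}(3)$ is that of its component orthogonal to $\mathfrak u(1)$, which gives the stated metric.

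On the other side, $Sp(1)=S^3$, and $SO(4)/SO(2)$ is the unit tangent bundle of $S^3$. The latter is diffeomorphic to $S^2\times S^3$, since $S^3$ is parallelizable.
\end{proof}

\begin{remark}
This pair is easy to test. The positive eigenvalues of $SO(4)/SO(2)$ up to $9$ are $3,4,8,9$, with multiplicities $8,6,27,32$. Those of $Sp(1)$ are $3,8$, with multiplicities $4,9$. For $U(3)/U(1)$ one finds the following values, where each representation is counted together with its dual:
\[
\begin{array}{l|cccccc}
\text{highest weight}&(1,0,0)&(1,1,0)&(1,0,-1)&(1,1,-1)&(2,0,0)&(2,1,0)\\ \hline
\text{eigenvalue}&3&4&6&7&8&9\\
\text{multiplicity}&12&6&32&24&36&32
\end{array}
\]
This agrees with the spectrum of the product.
\end{remark}

We can now prove the result announced in the Introduction.

\begin{theorem}
For every $n\ge7$ there are two simply connected closed Riemannian manifolds of dimension $n$ which are isospectral and not homotopy equivalent.
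\end{theorem}

\begin{proof}
For $n=7$ this is Theorem 3.2, and for $n=8$ it is Corollary 6.1. For $n\ge9$, take the products of $M_1$ and $M_2$ with a round sphere $S^{n-7}$. They are simply connected and isospectral. With coefficients in $\Z/2$, all classes of degree two on $M_1\times S^{n-7}$ still have square zero, while $y^2\ne0$ on $M_2\times S^{n-7}$.
\end{proof}

The conclusion persists if simple connectivity is replaced by any higher connectivity, even within homogeneous manifolds.

\begin{corollary}
For every $m\ge1$ there are two $(2m-1)$-connected homogeneous Riemannian manifolds of dimension $8m$ which are isospectral and have different Betti numbers in degree $2m$.
\end{corollary}

\begin{proof}
Take $l=m-1$ in Theorem 5.2(i). The first manifold is an $S^{4m-1}$-bundle over $S^{4m+1}$. It is $(4m-2)$-connected, so its Betti number in degree $2m$ is zero.

The second is the product of $S^{4m-1}$ with the unit tangent bundle of $S^{2m+1}$. This bundle has fibre $S^{2m}$, and it has a section because the base has odd dimension. So the second manifold is $(2m-1)$-connected and has $\pi_{2m}=\Z$. By the Hurewicz theorem, its Betti number in degree $2m$ is one.
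\end{proof}

Finally, $SO(2m+2)\times Sp(m)$ is semisimple for $m\ge1$, and $U(2m+1)$ is not. So Theorem 5.2(ii) has the following consequence, already in dimension nine.

\begin{corollary}
The spectrum of a bi-invariant metric on a compact connected Lie group determines neither the Lie algebra of the group nor whether the group is semisimple.
\end{corollary}

\end{document}
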